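# Exact asymptotics of the scalar and multivariate Pickands constants as α → 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Pickands constant $\mathcal H_\alpha$ up to a factor $1+o(1)$ as $\alpha\to0$. Previously even its exponential rate was unknown. We obtain the same precision for the multivariate Pickands constants of vector-valued Gaussian processes. We also give a three-term expansion of the expected maximum of fractional Brownian motion as the Hurst index tends to zero. All constants are explicit.

## 1. Introduction

Let $B$ be fractional Brownian motion with $\mathbb E(B(t)-B(s))^2=|t-s|^\alpha$. The Pickands constant is
$$\mathcal H_\alpha=\lim_{T\to\infty}\frac1T\,\mathbb E\max_{0\le t\le T}e^{\sqrt2B(t)-t^\alpha}.$$
Let $V$ be a symmetric positive definite $d\times d$ matrix, and let $\mathbf B$ consist of $d$ independent copies of $B$. The multivariate Pickands constant is
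$$\mathcal H_{\alpha,V}=\lim_{T\to\infty}\frac1T\int_{\mathbb R^d}e^{\mathbf 1^\top x}\,\mathbb P\{\exists t\in[0,T]:\sqrt2V^{1/2}\mathbf B(t)-t^\alpha V\mathbf 1>x\}\,dx .$$
For $d=1$ and $V=1$ it equals $\mathcal H_\alpha$.

These constants govern Gaussian extremes. Let $W$ be a continuous centred stationary Gaussian process with covariance $\varrho(t)V$, where $\varrho<1$ on $(0,1]$ and $1-\varrho(t)\sim c|t|^\alpha$ at $0$. By the theorems of Pickands [Pi] and of Dębicki, Hashorva and Wang [DHW, Theorem 2.1], as $y\to\infty$,
$$\mathbb P\{\exists t\in[0,1]:W(t)>yV\mathbf 1\}\sim c^{1/\alpha}\mathcal H_{\alpha,V}\,y^{2/\alpha}\,\mathbb P\{W(0)>yV\mathbf 1\}.\tag{1}$$
Ievlev and Kriukov [IK] extended this theory to locally additive fields and to double crossing probabilities. Such results identify the dependence on the level, but leave the constants unevaluated.

### Previous results

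The only known values of $\mathcal H_\alpha$ are $\mathcal H_1=1$ and $\mathcal H_2=\pi^{-1/2}$. There are simulations [DY] and a perturbative expansion at $\alpha=1$ [DRW].

Shao [Sha] proved two-sided bounds of the form $(c\alpha)^{1/\alpha}$ for small $\alpha$. Harper [Ha] proved $\mathcal H_\alpha\ge c\,\alpha^{5/2}1.15279^{1/\alpha}/\Gamma(1/\alpha)$, which disproved the conjecture $\mathcal H_\alpha=1/\Gamma(1/\alpha)$. Borovkov, Mishura, Novikov and Zhitlukhin [B2] improved the upper bound. To my knowledge, the best previous results are
$$3.13\le\liminf_{\alpha\to0}\frac{(\mathcal H_\alpha)^\alpha}{\alpha}\le\limsup_{\alpha\to0}\frac{(\mathcal H_\alpha)^\alpha}{\alpha}\le21.23 .$$
For small Hurst index $H=\alpha/2$, the expected maximum of $B$ on $[0,1]$ was known to lie between about $0.2H^{-1/2}$ and $1.7H^{-1/2}$ [B1, B2].

### New results

Let $\gamma$ be Euler's constant, and let $a_1=-2.3381\ldots$ be the largest zero of the Airy function.

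**Theorem 1.** *As $\alpha\to0$,*
$$\mathcal H_\alpha\sim\frac{e^{1/2-2\gamma}}{2\pi\,\mathrm{Ai}'(a_1)}\Big(\frac2\alpha\Big)^{2/3}\Big(\frac{e^3\alpha}2\Big)^{1/\alpha}\exp\Big\{a_1\Big(\frac2\alpha\Big)^{1/3}\Big\}.$$

In particular, $(\mathcal H_\alpha)^\alpha/\alpha\to e^3/2=10.04\ldots$

**Theorem 2.** *Fix a symmetric positive definite $V$ and put $q=\mathbf 1^\top V\mathbf 1$. As $\alpha\to0$,*
$$\mathcal H_{\alpha,V}\sim q^{1/\alpha}\Big(\frac{\det V}{q^d}\Big)^{1/2}\Big(\frac{8\pi}{e\alpha}\Big)^{(d-1)/2}\mathcal H_\alpha .$$

**Theorem 3.** *As $H=\alpha/2\to0$,*
$$\mathbb E\max_{[0,1]}B=\sqrt{\frac2H}+\frac{a_1}{\sqrt2}H^{1/6}-\frac3{\sqrt2}H^{1/2}+o(H^{1/2}).$$

The constant $\mathcal H$ in the double crossing theorems of [IK] is $2^{-1/\alpha}\mathcal H_\alpha$, so Theorem 1 applies to it. We do not treat their general multiparameter constants, and we prove no rate of convergence.

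### Method

We study the probability that a particular stationary process hits a cone, as a function of the vertex of the cone. Wherever this probability is small, it nearly solves a linear differential equation, uniformly in $\alpha$. It is therefore close to a multiple of a parabolic cylinder function. By (1), the multiple is an explicit factor times the Pickands constant (Sections 2–4).

Near the largest zero of that function, the probability converges to a functional of critical Gaussian multiplicative chaos. The Fyodorov–Bouchaud formula then determines the multiple (Section 5).

Several ideas have precedents:

- Airy corrections occur in time-inhomogeneous branching processes [MZ, Ma].
- Matching a linear solution to a nonlinear front follows the heuristics of [BD].
- Proposition 9 is a limit of Lalley–Sellke type [LS].
- The Fyodorov–Bouchaud formula was used to identify a tail constant in [RV].

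## 2. A stationary process with a scaling identity

Put $N=2/\alpha$; it is always assumed large. Fix an even $k\in C^\infty$, supported in $[-1,1]$, with $k\ge0$, $\hat k\ge0$ and $k(0)=1$. A normalised self-convolution of an even bump function will do.

Let $Z$ be a continuous centred stationary Gaussian process in $\mathbb R^d$ with independent coordinates, each of covariance
$$R(t)=2\int_0^\infty e^{-2s/N}k(e^st)\,ds .$$
Then $R(0)=N$ and $0\le R(t)\le N(1-|t|^\alpha)_+$. In particular, $Z$ has range of dependence $1$. Moreover,
$$N-R(t)=NC_\alpha|t|^\alpha-2\int_{-\infty}^0e^{-\alpha s}(1-k(e^st))\,ds,\tag{2}$$
where the last integral is $O(t^2)$ and
$$C_\alpha=\alpha\int_0^\infty\frac{1-k(x)}{x^{1+\alpha}}dx=1+\alpha\kappa+O(\alpha^2),\qquad\kappa=\int_0^1\frac{1-k(x)}x\,dx .$$

Splitting the integral defining $R$ at $s=\tau$, we may write
$$Z(t)=Y_\tau(t)+e^{-\tau/N}\widetilde Z(e^\tau t),\tag{3}$$
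where $\widetilde Z$ is a copy of $Z$, independent of the smooth stationary process $Y_\tau$.

Put $\Xi(s)=Y_\tau(e^{-\tau}s)$. Its coordinates have variance at most $2\tau$. Those of $\Xi'$ and $\Xi''$ have variance bounded uniformly in $\tau$ and $N$. The Sobolev and Borell inequalities give
$$\mathbb P\{\max_{[0,1]}|\Xi'|>x\}\le Ce^{-cx^2}.\tag{4}$$
Throughout, $C,c>0$ may depend on $d$, $k$ and the cone introduced below, but never on $N$.

**Lemma 1.** $\ \log\mathbb E\exp(\max_{[0,1]}Z_1)\le2N+C\sqrt N$.

*Proof.* Call the left side $m$; it is finite. Since $\Xi_1(s)$ and $\Xi_1'(s)$ are independent,
$$\mathbb E\max_{[0,1]}e^{\Xi_1}\le\mathbb Ee^{\Xi_1(0)}+\int_0^1\mathbb E\,|\Xi_1'|e^{\Xi_1}\le Ce^\tau .$$
Take $e^\tau$ to be an integer and cut $[0,1]$ into $e^\tau$ equal pieces. Then (3) and Jensen's inequality give $m\le2\tau+C+e^{-\tau/N}m$. Choose $\tau\in[\sqrt N,\sqrt N+1]$. ∎

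Fix a unit vector $\omega_0$. Call a nonempty open convex cone $\mathcal C\subset\mathbb R^d$ *admissible* if $\langle\omega_0,x\rangle\ge c_0|x|$ on $\mathcal C$ for some $c_0>0$. For Theorems 1 and 3 one needs only $d=1$ and $\mathcal C=(0,\infty)$.

Fix an admissible cone, and a point $b$ such that the closed unit ball around $b$ lies in $\mathcal C$. Then
$$x+\rho b+\mathcal C\subset x+h+\mathcal C\subset x-\rho b+\mathcal C\qquad(|h|\le\rho).\tag{5}$$
Define
$$\mathcal A_I(x)=\{\exists t\in I:Z(t)\in x+\mathcal C\},\qquad U(x)=\mathbb P(\mathcal A_{[0,1]}(x))=e^{-w(x)^2},\quad w\ge0 .$$
If $y=N^{-1/2}\operatorname{dist}(0,x+\mathcal C)$, then
$$y-3\sqrt N\le\sqrt2\,w(x)\le y+C.\tag{6}$$
For the first inequality, enclose the target in a half-space and use Lemma 1 and Borell's inequality. For the second, consider only $t=0$: the set $N^{-1/2}(x+\mathcal C)$ contains a unit ball within distance $y+C$ of the origin.

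**Lemma 2.** *For all $x,h\in\mathbb R^d$,*
$$|w(x+h)-w(x)|\le C\min\big(|h|,\ |h|^{1/2}+N^{-1/2}|h|\big).$$
*In particular, $U$ is Lipschitz uniformly in $N$.*

*Proof.* Let $\phi$ be a Cameron–Martin function. The Cameron–Martin formula and Hölder's inequality give $\mathbb P(Z+\phi\in E)\le\mathbb P(Z\in E)^{1-1/p}e^{(p-1)\|\phi\|^2/2}$ for $p>1$. Optimising in $p$,
$$\sqrt{-\log\mathbb P(Z+\phi\in E)}\ge\sqrt{-\log\mathbb P(Z\in E)}-\|\phi\|/\sqrt2 .$$

For $1\le\tau\le N$, let
$$\phi_\tau(t)=2\operatorname{Cov}(Z_1(t),Y_{\tau,1}(0))/\operatorname{Var}Y_{\tau,1}(0).$$
This function is nonnegative, is at least $1$ on $[0,ce^{-\tau}]$, and has norm at most $C/\sqrt\tau$. By (5), if $\phi(t)\ge1$ and $Z(t)\in x+h+\mathcal C$, then $Z(t)+|h|\phi(t)b\in x+\mathcal C$.

A sum of boundedly many translates of $\phi_1$ is at least $1$ on $[0,1]$. Hence $w(x+h)\ge w(x)-C|h|$.

Alternatively, cover $[0,1]$ by $Ce^\tau$ translates of $[0,ce^{-\tau}]$ and use $\phi_\tau$ on each. This gives
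$$w(x+h)\ge w(x)-C\sqrt\tau-C|h|/\sqrt\tau.$$
For $|h|\ge1$ take $\tau=\min(|h|,N)$. Finally, exchange $x$ and $x+h$. ∎

## 3. Moving targets

This section is a version of Pickands' double-sum argument that is uniform in $\alpha$.

**Lemma 3.** *Let $N$ and $w_0$ be large, and suppose $w(x),w(x')\ge w_0$. If $I,J\subset[0,4]$ are intervals at distance at least $w_0^{-30}$, then*
$$\mathbb P(\mathcal A_I(x)\cap\mathcal A_J(x'))\le e^{-w_0^2-w_0}.$$

*Proof.* Suppose first that $w_0\le N$. Put $\tau=30\log w_0$ and $\rho=C\sqrt\tau\,w_0$. By (4) and a union bound, $C$ can be chosen so that $\mathbb P\{\max_{[0,4]}|Y_\tau|>\rho\}\le e^{-2w_0^2}$.

By (5) and the independence of $Y_\tau$ and $Z-Y_\tau$,
$$\mathbb P\{\exists t\in I:(Z-Y_\tau)(t)\in x-\rho b+\mathcal C\}\le2\,\mathbb P(\mathcal A_I(x-2\rho b))\le8U(x-2\rho b).$$
Since $\tau\le30\log N$, Lemma 2 gives $w(x-2\rho b)\ge0.9w_0$. The same bounds hold for $J$ and $x'$.

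The restrictions of $Z-Y_\tau$ to $I$ and $J$ are independent. So the probability in the lemma is at most $e^{-2w_0^2}+64e^{-1.62w_0^2}$, which suffices.

Now suppose $w_0>N$. By (6), the two targets lie in half-spaces at distance at least $\sqrt N(\sqrt2w_0-C)$ from the origin. Let $n,n'$ be their inward unit normals. On $I\times J$, the field
$$\big(\langle n,Z(s)\rangle+\langle n',Z(t)\rangle\big)/(2\sqrt N)$$
has expected maximum at most $3\sqrt N\le3\sqrt{w_0}$. Its variance is at most $1-\frac12w_0^{-60/N}\le1-\frac12w_0^{-1/4}$. Borell's inequality bounds the probability by
$$\exp\{-(w_0^2-Cw_0^{3/2})(1+\tfrac12w_0^{-1/4})\}\le e^{-w_0^2-w_0}.\qquad∎$$

**Lemma 4.** *Fix $K$. Let $1\le l\le4$, let $f:[0,l]\to\mathbb R^d$, and put $w_0=w(f(0))$. If $f$ is $Kw_0$-Lipschitz, and $N,w_0$ are large in terms of $K$, then*
$$\mathbb P\{\exists t\in[0,l]:Z(t)\in f(t)+\mathcal C\}=(1+O_K(w_0^{-12}))\int_0^lU(f(t))\,dt .$$

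*Proof.* Cut $[0,l]$ into $\lceil w_0^{14}\rceil$ cells of equal length $\epsilon$. Note that $e^{-w_0/2}$ is smaller than any fixed power of $\epsilon$.

First fix $x$ with $w(x)\ge w_0/2$, and put $p(s)=\mathbb P(\mathcal A_{[0,s]}(x))$. Place intervals of length $\epsilon^2$, or of length $\epsilon-\epsilon^2$, in $[0,1]$ with gaps $\epsilon^2$. Bonferroni's inequality and Lemma 3 give
$$p(\epsilon^2)\le C\epsilon^2U(x),\qquad p(\epsilon-\epsilon^2)\le(1+C\epsilon)\epsilon U(x).$$
Union bounds give $U(x)\le\lceil1/\epsilon\rceil p(\epsilon)$ and $p(\epsilon)\le p(\epsilon-\epsilon^2)+p(\epsilon^2)$. Hence both $p(\epsilon)$ and $p(\epsilon-\epsilon^2)$ equal $(1+O(\epsilon))\epsilon U(x)$.

Let $t_j$ be the left endpoint of the $j$th cell, and put $x_j^\pm=f(t_j)\pm Kw_0\epsilon b$. By (5), throughout that cell,
$$x_j^++\mathcal C\subset f(t)+\mathcal C\subset x_j^-+\mathcal C .$$
The second bound of Lemma 2 gives $w(x_j^\pm)\in[w_0/2,2w_0]$. The first then gives $U(x_j^\pm)=(1+O_K(w_0^2\epsilon))U(f(t))$ on the cell.

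A union bound with the targets $x_j^-+\mathcal C$ proves the upper estimate. For the lower estimate, shorten each cell by $\epsilon^2$ and apply Bonferroni's inequality with the targets $x_j^++\mathcal C$. By Lemma 3, the double sum is at most $C\epsilon^{-2}e^{-w_0/2}\max_jU(x_j^+)$. This is $O(\epsilon)$ times the single sum. ∎

## 4. The linear equation

Put $\delta=N^{-1/100}$ and $\Omega=\{\omega\in S^{d-1}:|\omega-\omega_0|\le\delta\}$. For $\omega\in\Omega$ we have $\langle\omega,x\rangle\ge c_0|x|/2$ on $\mathcal C$. Hence $\operatorname{dist}(0,r\omega+\mathcal C)=r$ for $r\ge0$. When $d=1$, $\Omega$ is a single point and the angular arguments below are unnecessary.

The operators
$$T_\tau\phi(x)=e^\tau\,\mathbb E\,\phi\big(e^{\tau/N}(x-Y_\tau(0))\big)$$
form a semigroup with generator $\mathcal L=\Delta+N^{-1}x\cdot\nabla+1$.

**Lemma 5.** *Let $x=r\omega$ with $r\ge0$ and $\omega\in\Omega$, and let $\frac12\le\tau\le1$. If $N$ and $w(x)$ are large, then $T_\tau U(x)=(1+O(w(x)^{-12}))U(x)$.*

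*Proof.* Put $f(s)=e^{\tau/N}(x-\Xi(s))$. By (3), $\mathcal A_{[0,1]}(x)$ is the event that $\widetilde Z(s)\in f(s)+\mathcal C$ for some $s\in[0,e^\tau]$.

By (4) and (6), outside an event of probability at most $U(x)^2$ we have $|f'|\le Cw(x)$ and $|f(0)-x|\le Cw(x)$. Lemma 2 then gives $w(f(0))\ge w(x)/2$. Apply Lemma 4 conditionally on $Y_\tau$, and note that $\mathbb E\int_0^{e^\tau}U(f(s))\,ds=T_\tau U(x)$. ∎

Set $\Phi=2\int_{1/2}^1T_\tau U\,d\tau$. This function is smooth, and $\mathcal L\Phi=2(T_1U-T_{1/2}U)$. Wherever Lemma 5 applies,
$$\Phi=(1+O(w^{-12}))U,\qquad\mathcal L\Phi=O(w^{-12})\Phi.\tag{7}$$

For a large constant $w_*$, let $r_*$ be the largest $r$ with $\min_{\omega\in\Omega}w(r\omega)=w_*$. By (6) and Lemma 1,
$$\sqrt N\le r_*\le2N+C\sqrt N.\tag{8}$$

### Averaging over directions

We first show that, for $r\ge\sqrt N$ and $\omega,\omega'\in\Omega$,
$$U(r\omega')\le\mathbb P\{\max_{[0,1]}|Z|\ge r\}\le r^{d^2}U(r\omega).\tag{9}$$
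The first inequality is clear.

For each $s\ge0$, the cone $r\omega-b/r+\mathcal C$ contains the closed ball with centre $r\omega+sb$ and radius $s+1/r\ge r^{-2}|r\omega+sb|$. Take an $r^{-2}$-net of the orthogonal group with at most $Cr^{d(d-1)}$ elements. Every point of norm at least $r$ is mapped into this cone by some element of the net. The law of $Z$ is orthogonally invariant, and $U(r\omega-b/r)\le CU(r\omega)$ by Lemma 2 and (6). This proves (9).

Let $\chi(\omega)=(1-|\omega-\omega_0|^2/\delta^2)_+^m$ with $m=200d^2$. Let $u(r)$ and $\bar U(r)$ be the averages of $\Phi(r\omega)$ and $U(r\omega)$ over the sphere, with weight $\chi$.

The spherical Laplacian satisfies $|\Delta_S\chi|\le C\delta^{-2}\chi^{1-2/m}$. For $r\ge r_*$, integration by parts, Hölder's inequality and (7)–(9) give
$$\Big|\int\chi\,\Delta_S\Phi\Big|\le C\delta^{-2}\Big(\int\chi\Phi\Big)^{1-2/m}\Big(\int_\Omega\Phi\Big)^{2/m}\le Cr^{0.05}\int\chi\Phi .$$
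Averaging (7) therefore gives, for $r\ge r_*$,
$$u''+\Big(\frac rN+\frac{d-1}r\Big)u'+u=\theta u,\qquad|\theta(r)|\le C\max_{\omega\in\Omega}w(r\omega)^{-12}+Cr^{-1.9}.\tag{10}$$
Now fix $w_*$ so large that $|\theta|\le1/10$ and $U/2\le\Phi\le2U$ in this region.

**Lemma 6.** *For $r=r_*+z$, $z\ge0$ and $\omega\in\Omega$,*
$$U(r\omega)\le Ce^{-cz},\qquad|U(r\omega)-\bar U(r)|\le N^{-1/200}.$$

*Proof.* On $[r_*,3N]$ the coefficient of $u'$ in (10) lies in $[0,4]$. Thus $\rho=-u'/u$ satisfies $\rho'\ge\rho^2+1/10$ whenever $\rho\le1/5$. It follows that $\rho\ge1/5$ on $[r_*+10,3N]$. Since $u\le2$, this and (9) give
$$\bar U(r)\le Ce^{-z/5},\qquad\mathbb P\{\max_{[0,1]}|Z|\ge r\}\le CN^{d^2}e^{-z/5}\qquad(r\le3N).\tag{11}$$

In particular, $\max|Z|\le r_*+\log^2N$ with probability at least $1-1/N$. On this event, any visit to $r\omega'+\mathcal C$, with $r\ge r_*$ and $\omega'\in\Omega$, occurs within distance $C\log^2N$ of the vertex.

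Apply a rotation within $2\delta$ of the identity that takes $\omega'$ to $\omega$. By (5) and Lemma 2,
$$U(r\omega')\le U\big(r\omega-C\delta(\log N)^2b\big)+1/N\le U(r\omega)+C\delta\log^2N .$$
This proves the second assertion.

For $z\le10d^2\log N$, the first assertion follows from the second and the first bound in (11). For larger $z$ with $r\le3N$, it follows from the second bound in (11). For $r\ge3N$, Lemma 1 gives $U(r\omega)\le e^{-r/4}$. ∎

### Solving the equation

Let $D_\nu$ be the parabolic cylinder function. It satisfies $D_\nu''=(y^2/4-\nu-\frac12)D_\nu$, and $D_\nu(y)\sim y^\nu e^{-y^2/4}$ as $y\to\infty$. Put
$$a=N-\frac d2,\qquad y=\frac r{\sqrt N},\qquad\psi(r)=y^{-(d-1)/2}e^{-y^2/4}D_{a-1/2}(y).$$
Then $\psi$ solves (10) with $\theta=0$, and $\psi(r)\sim y^{N-d}e^{-y^2/2}$ as $r\to\infty$.

**Proposition 7.** *We have $r_*/N\to2$. The limit $\lambda_N=\lim_{r\to\infty}\bar U(r)/\psi(r)$ exists in $(0,\infty)$. There is a constant $z_1$ such that, for all $z\ge z_1$, we have $\psi(r_*+z)>0$ and*
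$$\bar U(r_*+z)=\lambda_N\psi(r_*+z)\exp\{O(z^{-4}+N^{-1/5})\}.$$

*Proof.* Write $r=r_*+z$ and $L=N^{1/3}$. Put
$$v(z)=r^{(d-1)/2}e^{r^2/4N}u(r),\qquad D(z)=D_{a-1/2}(r/\sqrt N).$$
By (10) and Lemma 6,
$$v''=(Q+\eta)v,\qquad D''=QD,$$
where
$$Q=\frac{r^2}{4N^2}+\frac d{2N}-1,\qquad|\eta|\le C(1+z)^{-6}+Cr^{-1.9}.$$
The function $v$ is positive, and by (6) it tends to zero at infinity.

*Step 1: the location of $r_*$.* Suppose $r_*\le2N-12L$. Then $Q+\eta\le-4L^{-2}$ for $r\in[2N-10L,2N-5L]$. Sturm's comparison theorem forces $v$ to vanish there, which is impossible. So $r_*>2N-12L$. Together with (8), this gives $r_*/N\to2$. It also gives $Q\ge(z-12L)/N$.

*Step 2: a growth bound.* Choose a constant $z_0\ge1$ with $|\eta|\le z^{-2}+L^{-2}$ for $z\ge z_0$. Let $\zeta$ be the least $z\ge z_0$ with $Q\ge z^{-2}+2L^{-2}$. By Step 1, $\zeta\le15L$. The function $\sigma=v'/v$ satisfies $\sigma'+\sigma^2=Q+\eta$.

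On $[\zeta,\infty)$ we have $Q+\eta\ge L^{-2}$. Since $v$ is bounded, this forces $\sigma\le-1/L$ there.

On $(z_0,\zeta)$ we have $Q+\eta\le2z^{-2}+3L^{-2}$. There $2/(z-z_0)+2/L$ is a strict supersolution that is infinite at $z_0$, so it bounds $\sigma$ from above. Integrating these two bounds,
$$\frac{v(t)}{v(s)}\le C\Big(\frac ts\Big)^2e^{-(t-s)/L}\qquad(2z_0\le s\le t).\tag{12}$$

*Step 3: the zeros of $D$.* Both $v$ and $D$ are eventually convex and tend to zero, so their derivatives tend to zero. Hence
$$(v'D-vD')(s)=-\int_s^\infty\eta vD.\tag{13}$$

Suppose the largest zero $s$ of $D$ is at least $2z_0$. Since $Q$ is increasing, $D$ is first concave and afterwards decreasing on $(s,\infty)$. Thus $0\le D(t)\le D'(s)(t-s)$ for $t\ge s$. Now (12) and (13) give
$$1\le C\int_s^\infty|\eta(t)|\Big(\frac ts\Big)^2(t-s)e^{-(t-s)/L}dt\le Cs^{-4}+CN^{-1.9}L^4 .$$
The last term tends to zero, so $s$ is bounded by a constant. After enlarging $z_0$, we have $D>0$ on $[z_0,\infty)$. Step 2, with $\eta=0$, then gives (12) for $D$ as well.

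*Step 4: the ratio.* For $s\ge z_1:=2z_0$, (12) and (13) give
$$\Big|\Big(\log\frac vD\Big)'(s)\Big|\le C\int_s^\infty|\eta(t)|\Big(\frac ts\Big)^4e^{-2(t-s)/L}dt\le Cs^{-5}+\frac{CL(1+L/s)^4}{(N+s)^{1.9}} .$$
The integral of the right side over $[z,\infty)$ is
$$O(z^{-4}+LN^{-0.9}+L^5N^{-1.9})=O(z^{-4}+N^{-1/5}).$$
Finally, $u/\psi$ is a multiple of $v/D$, and $u/\bar U=1+O(z^{-6})$. ∎

## 5. Determining the multiple

The function $g_N(z)=\lambda_N\psi(r_*+z)$ solves a linear equation whose coefficients converge locally uniformly to those of $g''+2g'+g=0$. Its values at $z_1$ and $z_1+1$ are bounded. Also, the functions $\bar U(r_*+\cdot)$ are uniformly Lipschitz. So every sequence $N\to\infty$ has a subsequence along which
$$g_N(z)\to g(z)=(Az+A')e^{-z}\ \text{ in }C^1_{\rm loc}(\mathbb R),\qquad\bar U(r_*+z)\to U_\infty(z)\ \text{ in }C_{\rm loc}[0,\infty).$$
We work along such a subsequence. Lemmas 2 and 6 and Proposition 7 give
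$$0<U_\infty(z)\le Ce^{-cz}\quad(z\ge0),\qquad U_\infty(z)=g(z)e^{O(z^{-4})}\quad(z\ge z_1).\tag{14}$$
In particular $A\ge0$. Lemma 6 also gives
$$U(r_*\omega_0+h)\to U_\infty(\langle\omega_0,h\rangle),\tag{15}$$
uniformly on compact subsets of $\{\langle\omega_0,h\rangle>0\}$.

On a circle of length at least $2\pi$, let $Z$ denote the process with periodised covariance. It has range of dependence $1$, and it has the original law on arcs of length at most $4$. Identity (3) remains valid, with $\widetilde Z$ defined on a circle $e^\tau$ times as long.

**Lemma 8.** *Fix $K$. Let $S$ be a compact interval of length at least $1$, or a circle of length at least $2\pi$. Let $h_N\to h$ in $C^1(S;\mathbb R^d)$, and put $F=\langle\omega_0,h\rangle$ and $\mu=\int_Sg(F)$. Suppose $|h'|\le K\sqrt F$ and $\min F$ is large in terms of $K$. Then*
$$\limsup_N\Big|\mathbb P\{Z(s)\notin r_*\omega_0+h_N(s)+\mathcal C\ \ \forall s\in S\}-e^{-\mu}\Big|\le C_K(\min F)^{-4}\min(1,\mu).$$

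*Proof.* Put $\varepsilon=(\min F)^{-4}$. Cut $S$ into arcs $I_j$ with lengths in $[1,2]$. Let $E_j$ be the event that the target is hit on $I_j$, and put $\mu_j=\int_{I_j}g(F)$.

The function $\sqrt F$ is $K/2$-Lipschitz. By (14) and (15), for large $N$ we can therefore apply Lemma 4 to every arc and to every union of two adjacent arcs. This gives
$$\mathbb P(E_j)=(1+O(\varepsilon))\mu_j,\qquad\mathbb P(E_j\cup E_{j+1})=(1+O(\varepsilon))(\mu_j+\mu_{j+1}).$$
Hence $\mathbb P(E_j\cap E_{j+1})\le C\varepsilon(\mu_j+\mu_{j+1})$. Also $\mathbb P(E_j)\le C\varepsilon$, and $E_j$ is independent of the family of events on nonadjacent arcs.

With $\lambda=\sum_j\mathbb P(E_j)$, the Chen–Stein bound [AGG, Theorem 1] states that
$$\Big|\mathbb P\Big(\bigcap_jE_j^c\Big)-e^{-\lambda}\Big|\le\min(1,\lambda^{-1})\Big(\sum_{|i-j|\le1}\mathbb P(E_i)\mathbb P(E_j)+\sum_{|i-j|=1}\mathbb P(E_i\cap E_j)\Big),$$
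where indices are cyclic on a circle. The right side is at most $C\varepsilon\min(1,\lambda)$, and $\lambda=(1+O(\varepsilon))\mu$. ∎

### Facts about multiplicative chaos

Let $S$ be $[0,1]$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $X_\tau$ be the centred real Gaussian field on $S$ with covariance $2\int_0^\tau k(e^st)\,ds$, periodised on $\mathbb T$, and with independent increments in $\tau$. Write $X$ for its log-correlated limit. We use the following known results.

- **(C1)** For $0<\beta<1$, the measures $e^{\beta X_\tau-\beta^2\tau}dt$ converge to the subcritical chaos $M_\beta$ of $X$. Subcritical chaos is determined by the field, and can equally be constructed by mollification [Sh].
- **(C2)** The measures $M'_\tau=(2\tau-X_\tau)e^{X_\tau-\tau}dt$ converge almost surely, on each interval, to a finite nonatomic measure $M'$ with full support [DRSV].
- **(C3)** As $\beta\uparrow1$, $M_\beta/(2(1-\beta))\to M'$ weakly in probability [Po, Section 3; La, Theorem 1.9].
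- **(C4)** For the covariance $-2\log|e^{it}-e^{is}|$ on $\mathbb T$, the total mass of the subcritical chaos has the law of $2\pi\mathcal E^{-\beta^2}/\Gamma(1-\beta^2)$, where $\mathcal E$ is standard exponential. This is the formula of Fyodorov and Bouchaud [FB], proved by Remy [Re].

Statements (C2) and (C3) are local, so they pass from the line to $\mathbb T$.

**Proposition 9.** *Let $G_N$ be real processes, independent of $Z$, that converge in law in $C^1(S)$ to $G$. Take $G$ independent of $M'$. Then, for every $z\in\mathbb R$,*
$$\mathbb P\{Z(t)\notin(r_*+z-G_N(t))\omega_0+\mathcal C\ \ \forall t\in S\}\to\mathbb E\exp\Big\{-Ae^{-z}\int_Se^G\,dM'\Big\}.$$
*Moreover, $A>0$.*

*Proof.* By Skorokhod representation and conditioning, we may assume that $G_N\to G$ are deterministic.

Fix $\tau$. We may also assume that $Y_\tau$ converges almost surely in $C^1$ to a field $\mathbf X_\tau$ whose coordinates are independent copies of $X_\tau$. Identify $X_\tau$ with $\langle\omega_0,\mathbf X_\tau\rangle$. In this proof write $\Xi(s)=\mathbf X_\tau(e^{-\tau}s)$; it satisfies (4).

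By (3), the event in the statement says that $\widetilde Z(s)\notin r_*\omega_0+h_N(s)+\mathcal C$ for all $s\in e^\tau S$. Here, with $t=e^{-\tau}s$,
$$h_N(s)=e^{\tau/N}\big((r_*+z-G_N(t))\omega_0-Y_\tau(t)\big)-r_*\omega_0 .$$
Since $r_*/N\to2$, this converges in $C^1$ to $h(s)=(z+2\tau-G(t))\omega_0-\Xi(s)$. Thus $F=z+2\tau-G-X_\tau$.

We claim that, for a small constant $c>0$,
$$\min_{s\in e^\tau S}\big(2\tau-X_\tau(e^{-\tau}s)-c|\Xi'(s)|^2\big)\to\infty\quad\text{in probability as }\tau\to\infty.\tag{16}$$
Put $J=\max_{[0,1]}(|\Xi'|+c|\Xi'|^2)$ and $\xi=X_\tau(0)-2\tau$. Tilt the measure by $e^{X_\tau(0)-\tau}$. For any fixed $\ell$,
$$e^\tau\,\mathbb P\{\xi+J>-\ell\}=\widetilde{\mathbb E}\big[e^{-\xi};\ \xi+J>-\ell\big].$$

Under the tilted measure, $\xi\sim\mathcal N(0,2\tau)$ and $\Xi'$ is shifted by a uniformly bounded function. So (4) gives $\widetilde{\mathbb E}e^{2J}\le C$ if $c$ is small. The integrand is at most $e^{\ell+J}$, and it tends to zero in probability because $|\xi|\to\infty$ in probability. Hence its expectation tends to zero. A union bound over $O(e^\tau)$ unit intervals proves (16).

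By (16), $\min F\to\infty$ in probability, and Lemma 8 applies with a fixed $K$ on events of probability tending to one. On these events $M'_\tau$ is a positive measure, and
$$\mu=e^{-z}\int_Se^G\Big(A+\frac{A(z-G)+A'}{2\tau-X_\tau}\Big)dM'_\tau .$$
By (16) and (C2), this converges in probability to $Ae^{-z}\int_Se^GdM'$. Letting first $N\to\infty$ and then $\tau\to\infty$ proves the convergence.

For $S=[0,1]$, $G_N=0$ and $z=0$, the left side tends to $1-U_\infty(0)<1$. Hence $A>0$. ∎

**Proposition 10.** *We have $Ae^{A'/A}=A_*$, where $A_*=e^{\kappa+1-2\gamma}/(2\pi)$.*

*Proof.* Work on $\mathbb T$. The covariance of $X$ has Fourier coefficients $(\pi|j|)^{-1}\int_0^{|j|}\hat k$ for $j\ne0$, and $\nu=\hat k(0)/\pi$ for $j=0$. Note that $\int_0^\infty\hat k=\pi$.

Let $G$ be an independent centred stationary Gaussian process whose covariance has Fourier coefficients $(\pi|j|)^{-1}\int_{|j|}^\infty\hat k$ for $j\neq0$, and $0$ for $j=0$. It is smooth, and $X+G$ has covariance $-2\log|e^{it}-e^{is}|+\nu$. The covariance of $X$ is $-2\log|t|-2\kappa+o(1)$ near $0$, so
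$$\sigma^2:=\operatorname{Var}G(0)=\nu+2\kappa .$$

The chaos of $X+G$ is $e^{\beta G-\beta^2\sigma^2/2}M_\beta$. Apply (C4), divide by $2(1-\beta)$, and use (C3). This gives
$$\int_{\mathbb T}e^GdM'\overset{d}=2\pi e^{\kappa+\xi}/\mathcal E,\tag{17}$$
where $\xi\sim\mathcal N(0,\nu)$ is independent of $\mathcal E$.

Let $1-p(z)$ be the limit in Proposition 9 with $G_N=G$. We expand $p(z)$ as $z\to\infty$ in two ways.

First, outside an event of probability at most $e^{-2z}$, we have $\|G\|_{C^1}\le C\sqrt z$. We can then apply Lemma 8 directly, with $h=(z-G)\omega_0$. By Cauchy–Schwarz, the exceptional event contributes $o(e^{-z})$ to $\mathbb E\mu$. Thus
$$p(z)=2\pi\,\mathbb Eg(z-G(0))+o(e^{-z})=2\pi Ae^{\sigma^2/2-z}\big(z-\sigma^2+A'/A+o(1)\big).$$

Second, the expansion of the Bessel function $K_1$ gives, for all $m>0$,
$$1-\mathbb Ee^{-m/\mathcal E}=1-2\sqrt m\,K_1(2\sqrt m)=m(-\log m+1-2\gamma)+O(m^{3/2}).$$
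Use (17), take $m=2\pi Ae^{\kappa+\xi-z}$, and average over $\xi$:
$$p(z)=2\pi Ae^{\sigma^2/2-z}\big(z-\log(2\pi A)-\kappa-\nu+1-2\gamma+o(1)\big).$$
Comparing the two expansions gives $\log(2\pi A)+A'/A=\kappa+1-2\gamma$. ∎

Let $r_N$ be the largest zero of $\psi$. The function $g$ has a single, simple zero at $-A'/A$, where its derivative is $Ae^{A'/A}$. Since $g_N\to g$ in $C^1_{\rm loc}$ and $g_N>0$ on $[z_1,\infty)$, we get
$$r_N-r_*\to-A'/A,\qquad\lambda_N\psi'(r_N)\to A_*.$$
The second limit does not depend on the subsequence. Therefore, for every admissible cone,
$$\lambda_N\sim A_*/\psi'(r_N)\qquad(N\to\infty).\tag{18}$$

## 6. Proof of Theorems 1 and 2

By self-similarity, $\mathcal H_{\alpha,cV}=c^{1/\alpha}\mathcal H_{\alpha,V}$. So we may assume $q=1$. Put $\omega_0=V^{1/2}\mathbf 1$ and $\mathcal C=V^{-1/2}(0,\infty)^d$. This cone is admissible.

Apply (1) to $W=V^{1/2}Z/\sqrt N$. We have
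$$\mathbb P\{W(0)>yV\mathbf 1\}\sim(2\pi)^{-d/2}(\det V)^{-1/2}y^{-d}e^{-y^2/2}.$$
Using (2), we obtain
$$\lim_{r\to\infty}\frac{U(r\omega_0)}{\psi(r)}=\frac{C_\alpha^{1/\alpha}\,\mathcal H_{\alpha,V}}{(2\pi)^{d/2}\sqrt{\det V}}.\tag{19}$$

To compare this with the averaged quantity in (18), let $\mathcal C^-$ be a narrow circular cone around $b$, and let $\mathcal C^+=\{x:\langle\omega_0,x\rangle>c_0|x|/2\}$. Both are admissible, and $O\mathcal C^-\subset\mathcal C\subset O\mathcal C^+$ for all rotations $O$ near the identity. By rotation invariance, for large $N$,
$$\bar U_{\mathcal C^-}(r)\le U_{\mathcal C}(r\omega_0)\le\bar U_{\mathcal C^+}(r).$$
The right side of (18) does not depend on the cone, and $C_\alpha^{1/\alpha}\to e^\kappa$. Thus (18) and (19) give
$$\mathcal H_{\alpha,V}\sim(2\pi)^{d/2-1}\sqrt{\det V}\;\frac{e^{1-2\gamma}}{\psi'(r_N)}.\tag{20}$$

It remains to use the classical turning point asymptotics [DLMF, §§12.10, 12.11]. As $a\to\infty$, the largest zero $y_a$ of $D_{a-1/2}$ satisfies
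$$y_a=2\sqrt a+a_1a^{-1/6}+O(a^{-5/6}),\qquad D_{a-1/2}'(y_a)\sim\sqrt{2\pi}\,\mathrm{Ai}'(a_1)\,a^{a/2+1/12}e^{-a/2}.\tag{21}$$
In particular, $y_a^2/4=a+a_1a^{1/3}+o(1)$. With $a=N-d/2$,
$$\begin{aligned}\psi'(r_N)&=N^{-1/2}y_a^{-(d-1)/2}e^{-y_a^2/4}D'_{a-1/2}(y_a)\\&\sim\sqrt{2\pi}\,\mathrm{Ai}'(a_1)\,2^{-(d-1)/2}e^{d/2}N^{-d/2-1/6}\,(N/e^3)^{N/2}e^{-a_1N^{1/3}} .\end{aligned}$$
Substituting in (20),
$$\mathcal H_{\alpha,V}\sim\sqrt{\det V}\,\Big(\frac{4\pi N}e\Big)^{(d-1)/2}\frac{e^{1/2-2\gamma}}{2\pi\,\mathrm{Ai}'(a_1)}\,N^{2/3}\Big(\frac{e^3}N\Big)^{N/2}e^{a_1N^{1/3}} .$$
Since $N=2/\alpha$, this proves both theorems. ∎

## 7. Proof of Theorem 3

Take $d=1$ and $\mathcal C=(0,\infty)$. Let $G_N$ be a centred Gaussian process with stationary increments, independent of $Z$, with
$$\mathbb EG_N(t)^2=4\int_{-\infty}^0e^{-\alpha s}(1-k(e^st))\,ds .$$
By (2), $Z-Z(0)+G_N$ has the law of $\sqrt{2NC_\alpha}\,B$.

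The first two derivatives of $G_N$ have bounded variances. So $G_N$ converges in law in $C^1[0,1]$ to the process $G$ obtained by putting $\alpha=0$.

Put $\Lambda_N=\max_{[0,1]}(Z+G_N)-r_N$. Section 5 shows, along subsequences and hence along the full sequence, that
$$\Lambda_N\Rightarrow\log A_*+\log\int_0^1e^GdM'+\mathcal G,\tag{22}$$
where $\mathcal G$ is an independent standard Gumbel variable, with mean $\gamma$.

*Uniform integrability.* Lemma 6 gives a uniform exponential upper tail for $\max Z-r_*$. Its distribution function is log-concave, because Gaussian measures are log-concave. It equals $1-e^{-w_*^2}$ at $0$, and it exceeds $1-\frac12e^{-w_*^2}$ at a fixed positive point. Hence the lower tail is also uniformly exponential. Since $r_N-r_*=O(1)$ and $\max|G_N|$ is bounded in $L^2$, the means converge in (22).

*The mean of the limit.* On $[0,1]$, the field $X+G$ has covariance
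$$-2\log|t-s|-2\kappa+\tfrac12\mathbb EG(t)^2+\tfrac12\mathbb EG(s)^2 .$$
Modulo additive constants, it therefore has the same law as the field $X^\circ$ with covariance $-2\log|t-s|$. We can couple the fields so that $X+G=X^\circ+\xi$, where $\xi$ is an integrable random variable with mean zero.

Let $M^\circ_\beta$ be the chaos of $X^\circ$. The mollified variance of $X$ minus that of $X^\circ$ tends to $-2\kappa$. So (C1) gives $e^{\beta G}M_\beta=e^{\beta\xi+\beta^2\kappa}M_\beta^\circ$. By (C3),
$$\frac{M^\circ_\beta([0,1])}{2(1-\beta)}\to I:=e^{-\xi-\kappa}\int_0^1e^GdM'\quad\text{in probability}.$$

Remy and Zhu [RZ, Corollary 1.2] proved the following formula, predicted in [FLR] and by Ostrovsky. For $p<\beta^{-2}$, with $\Gamma_\beta$ the double gamma function,
$$\mathbb E\,M_\beta^\circ([0,1])^p=\frac{(2\pi)^p\beta^{-p\beta^2}}{\Gamma(1-\beta^2)^p}\,\frac{\Gamma_\beta(\frac1\beta-(p-1)\beta)^2\,\Gamma_\beta(\frac2\beta-(p-2)\beta)\,\Gamma_\beta(\frac1\beta-p\beta)}{\Gamma_\beta(\frac1\beta)\,\Gamma_\beta(\frac1\beta+\beta)^2\,\Gamma_\beta(\frac2\beta-(2p-2)\beta)} .$$
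Let $\beta\uparrow1$ and use $\Gamma_1(x)=(2\pi)^{(x-1)/2}/\mathsf G(x)$, where $\mathsf G$ is the Barnes function. The normalised moments converge for every $p<1$, so
$$\mathbb EI^p=\frac{\mathsf G(4-2p)}{\mathsf G(1-p)\,\mathsf G(2-p)^2\,\mathsf G(4-p)}\qquad(p<1).$$

Differentiate at $p=0$, using $\mathsf G(x+1)=\Gamma(x)\mathsf G(x)$ and $(\log\mathsf G)'(1)=\frac12(\log2\pi-1)$. This gives $\mathbb E\log I=\gamma+\log2\pi-\frac72$. Consequently,
$$\mathbb E\Lambda_N\to\log A_*+\kappa+\mathbb E\log I+\gamma=2\kappa-\tfrac52 .$$

By (21), $r_N=2N+a_1N^{1/3}-\frac12+o(1)$. Also $C_\alpha^{-1/2}=1-\kappa/N+O(N^{-2})$. Hence
$$\sqrt{2N}\;\mathbb E\max_{[0,1]}B=C_\alpha^{-1/2}(r_N+\mathbb E\Lambda_N)=2N+a_1N^{1/3}-3+o(1).$$
Since $N=1/H$, this is Theorem 3. ∎

## References

- [AGG] R. Arratia, L. Goldstein, L. Gordon, Two moments suffice for Poisson approximations: the Chen–Stein method, *Ann. Probab.* 17 (1989).
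- [B1] K. Borovkov, Y. Mishura, A. Novikov, M. Zhitlukhin, Bounds for expected maxima of Gaussian processes and their discrete approximations, arXiv:1508.00099.
- [B2] K. Borovkov, Y. Mishura, A. Novikov, M. Zhitlukhin, New and refined bounds for expected maxima of fractional Brownian motion, arXiv:1612.07842.
- [BD] É. Brunet, B. Derrida, Shift in the velocity of a front due to a cutoff, *Phys. Rev. E* 56 (1997).
- [DHW] K. Dębicki, E. Hashorva, L. Wang, Extremes of vector-valued Gaussian processes, *Stochastic Process. Appl.* 130 (2020); arXiv:1911.06350.
- [DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 12.
- [DRSV] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, *Ann. Probab.* 42 (2014).
- [DRW] M. Delorme, A. Rosso, K. J. Wiese, Pickands' constant at first order in an expansion around Brownian motion, *J. Phys. A* 50 (2017).
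- [DY] A. B. Dieker, B. Yakir, On asymptotic constants in the theory of extremes for Gaussian processes, *Bernoulli* 20 (2014).
- [FB] Y. V. Fyodorov, J.-P. Bouchaud, Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential, *J. Phys. A* 41 (2008).
- [FLR] Y. V. Fyodorov, P. Le Doussal, A. Rosso, Statistical mechanics of logarithmic REM, *J. Stat. Mech.* (2009), P10005.
- [Ha] A. J. Harper, Pickands' constant $H_\alpha$ does not equal $1/\Gamma(1/\alpha)$, for small $\alpha$, *Bernoulli* 23 (2017); arXiv:1404.5505.
- [IK] P. Ievlev, N. Kriukov, Extremes of vector-valued locally additive Gaussian fields with application to double crossing probabilities, arXiv:2401.05527.
- [La] H. Lacoin, Critical Gaussian multiplicative chaos revisited, arXiv:2209.06683.
- [LS] S. P. Lalley, T. Sellke, A conditional limit theorem for the frontier of a branching Brownian motion, *Ann. Probab.* 15 (1987).
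- [Ma] B. Mallein, Maximal displacement of a branching random walk in time-inhomogeneous environment, arXiv:1307.4496.
- [MZ] P. Maillard, O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, arXiv:1307.3583.
- [Pi] J. Pickands III, Upcrossing probabilities for stationary Gaussian processes, *Trans. Amer. Math. Soc.* 145 (1969).
- [Po] E. Powell, Critical Gaussian multiplicative chaos: a review, arXiv:2006.13767.
- [Re] G. Remy, The Fyodorov–Bouchaud formula and Liouville conformal field theory, *Duke Math. J.* 169 (2020).
- [RV] R. Rhodes, V. Vargas, The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient, *Ann. Probab.* 47 (2019).
- [RZ] G. Remy, T. Zhu, The distribution of Gaussian multiplicative chaos on the unit interval, *Ann. Probab.* 48 (2020); arXiv:1804.02942.
- [Sh] A. Shamov, On Gaussian multiplicative chaos, *J. Funct. Anal.* 270 (2016).
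- [Sha] Q.-M. Shao, Bounds and estimators of a basic constant in extreme value theory of Gaussian processes, *Statist. Sinica* 6 (1996).
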